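\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\calo}{\mathcal O}
\newcommand{\ol}{\overline}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Per}{Per}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{On the Brauer--Manin obstruction for zero-cycles in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
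\maketitle

\begin{abstract}
By a theorem of S.~Saito, the Brauer--Manin obstruction to zero-cycles of degree 1 is the only one on a curve whose Jacobian has finite Tate--Shafarevich group. We prove a theorem of the same kind for every smooth projective variety over a number field. Two further hypotheses enter, both about a single surface: the Bloch--Kato conjecture in weight zero, and the Hasse principle for unramified $H^3$. When $H^2(X,\calo_X)=0$, the first can be replaced by the finiteness of Tate--Shafarevich groups over function fields.
\end{abstract}
\tableofcontents

\section{Brauer--Manin obstruction}

We begin with the notation. Varieties are smooth, projective and geometrically connected unless we say otherwise. Let $X$ be a variety of dimension $d$ over a number field $k$. Write $X_v=X\times_kk_v$ and $\ol X=X\times_k\ol k$, and let $A$ be the Albanese variety. The group of zero-cycle classes of degree 0 is $A_0(X)$. The \emph{index} $I(X)$ is the order of the cokernel of $\deg\colon\CH_0(X)\to\Z$. For an abelian group $M$, the $\ell$-primary torsion is $M\{\ell\}$, and $M_{(\ell)}=M\otimes\Z_{(\ell)}$. The $\ell$-adic cycle class is written $\cl$.

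A family $(z_v)$ of local zero-cycles pairs with $\beta\in\Br X$ by
\[
\langle(z_v),\beta\rangle=\sum_v\operatorname{inv}_v\beta(z_v)\in\Q/\Z .
\]
For $B\subseteq\Br X$, let $Z_0^a(X)^B$ be the set of families of degree 1 orthogonal to $B$. By reciprocity it contains the global zero-cycles of degree 1. Colliot-Th\'el\`ene \cite{CT95,CT99} conjectured that
\begin{equation}\label{conj}
Z_0^a(X)^{\Br X}\neq\emptyset\quad\Longrightarrow\quad I(X)=1 .
\end{equation}

Saito \cite{Sa} proved this for curves when $\Sha^1(A)$ is finite. Eriksson and Scharaschkin \cite{ES} gave a short proof, and showed in any dimension that the same hypotheses force the generic period, a divisor of the index, to be 1. In higher dimension \eqref{conj} is known for varieties with special structure. Examples are the fibrations of \cite{HW} and, assuming finiteness of Tate--Shafarevich groups, the quotients of products of curves in \cite{CTSS}. Over global function fields, \eqref{conj} follows from the integral Tate conjecture for one-cycles on a regular model \cite{Sa,CT99}; see \cite{TX} for recent progress. For surfaces over such fields, Colliot-Th\'el\`ene and Kahn \cite{CTK} related it to unramified $H^3$. Theirs is the closest earlier work. We prove a number field counterpart which applies to all varieties.

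Let $S$ be a surface over $k$, let $\ell$ be a prime, and put $V=H^2(\ol S,\Q_\ell(1))$. We use two groups attached to $S$.

The first is the Selmer group $H^1_g(k,V)$ of classes which are unramified almost everywhere and de Rham above $\ell$. Since $V$ has weight 0, the conjectures of Bloch and Kato \cite[\S5]{BK} predict that it vanishes.

The second is
\[
\Sha^3_{\nr}(S)=\ker\Big[H^3_{\nr}(S,\Q/\Z(2))\to\prod_vH^3_{\nr}(S_v,\Q/\Z(2))\Big].
\]
For a curve with a rational point, the analogous kernel in degree 2 is $\Sha^1(A)$. The kernels one degree higher vanish, by Kato \cite{Kato} for curves and by Jannsen \cite{Ja} for surfaces. Whether $\Sha^3_{\nr}(S)$ vanishes is the arithmetic analogue of the question in \cite{CTK} on unramified $H^3$ of threefolds over finite fields.

\begin{Thm}\label{main}
Let $X$ be a variety of dimension at least $2$ over a number field $k$, and let $\ell$ be a prime with $Z_0^a(X)^{\Br X\{\ell\}}\ne\emptyset$. There is a surface $S$ over $k$, with a morphism to $X$, for which the conditions
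\begin{enumerate}
\item[(i)] $\Sha^1(A)\{\ell\}$ is finite,
\item[(ii)] $H^1_g(k,H^2(\ol S,\Q_\ell(1)))=0$,
\item[(iii)] $\Sha^3_{\nr}(S)\{\ell\}=0$
\end{enumerate}
imply that $\ell\nmid I(X)$.

Consequently, if these conditions hold for all abelian varieties and surfaces over $k$ and all $\ell$, then \eqref{conj} holds for every variety over $k$.
\end{Thm}

Nothing is assumed about the geometry of $X$, its reduction, or the real places of $k$. Neither the Tate conjecture nor the finiteness of $\Br X/\Br k$ is needed.

\begin{Thm}\label{second}
If $H^2(X,\calo_X)=0$, then {\rm(ii)} can be replaced by the finiteness of $\Sha^1\{\ell\}$ for Jacobians over global function fields of characteristic $\neq\ell$.
\end{Thm}

For example, a smooth complete intersection of dimension at least 3 has $A=0$, $H^2(X,\calo_X)=0$ and constant Brauer group. So finiteness of Tate--Shafarevich groups and (iii) give the Hasse principle for zero-cycles of degree 1 on all of them, whatever the degrees.

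These theorems are conditional. Conditions (ii) and (iii) are open in general, and we do not deduce \eqref{conj} from (i) alone.

The main difficulty lies at the places above $\ell$. Section 2 treats these unconditionally. Only Proposition \ref{local} and Corollary \ref{lift} are used afterwards, so a reader may take them for granted and go on to Section 3. Section 4 records the resulting approximation theorem.

\section{Construction of local classes}

For a de Rham representation $W$ of a $p$-adic field $K$, let $H^1_e(K,W)$ be the image of the Bloch--Kato exponential $D_{\dR}(W)/F^0\to H^1(K,W)$. The exponential kills
\[
D(W):=D_{\mathrm{cris}}(W)^{\varphi=1}\subseteq D_{\dR}(W),
\]
and the annihilator of $H^1_e(K,W)$ is $H^1_g(K,W^*(1))$; see \cite[\S3]{BK}.

\begin{Prop}\label{local}
Let $K$ be a finite extension of $\Q_p$.
\begin{enumerate}
\item[(a)] Let $X/K$ be a variety and let $a\in A_0(X)$ have torsion image in $A(K)$. Then $a\in p^NA_0(X)+A_0(X)_{\mathrm{tors}}$ for every $N$.
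\item[(b)] Let $S/K$ be a surface. Every class in $H^1_e(K,H^2(\ol S,\Q_p(2)))$ lifts to a class in $H^3(S,\Q_p(2))$ which vanishes on a dense open subset of $S$.
\end{enumerate}
\end{Prop}

Part (a) is a weak form of a conjecture in \cite{CT95}. Part (b) is a lower bound for the classes of coniveau one; upper bounds in terms of $H^1_g$ are studied in \cite{SS2}. We prove both by differentiating periods of loops of curves, in the spirit of Green and Griffiths \cite{GG}.

Until the end of Lemma \ref{key}, let $S$ be a surface over $\Q_p$ with a rational point. A \emph{configuration} $Z\to S$ is obtained from a finite disjoint union of smooth curves of $S$ by identifying some pairs of rational points having the same image in $S$. Put
\[
E(Z)=H_2(\ol S,\ol Z;\Q_p),
\]
the homology of the mapping cone. We use three facts.

\begin{enumerate}
\item[(1)] In a family of configurations with smooth components and disjoint marked sections, relative homology is a de Rham local system. Its $D_{\dR}$ is relative de Rham homology with the Gauss--Manin connection. This is the comparison theorem for smooth proper families \cite[\S8]{Sch}, applied to the diagram formed by $S$, the components and the nodes.

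\item[(2)] A de Rham local system $\mathbb L$ becomes horizontal semistable on a neighbourhood of any classical point, after a finite extension of the base field \cite{Sh}. So parallel transport identifies the $(\varphi,N)$-modules of nearby fibres. In particular it carries $D(\mathbb L_0)$ into $D(\mathbb L_t)$ for rational points $t$ near a rational point $0$.

\item[(3)] Let $x\neq x'$ be rational points of a curve $C$ with Jacobian $J$. By \cite[3.10--3.11]{BK}, $D(V_pJ)=0$ and the Kummer class of $x'-x$ is the exponential of its logarithm. Hence there is a unique
\[
\gamma_{x,x'}\in D\big(H_1(\ol C,\{x,x'\})\big)
\]
with boundary $x'-x$, and its pairing with a holomorphic form is the abelian integral.
\end{enumerate}

By (2) and uniqueness, $\gamma_{x,x'}$ is horizontal when $C$, $x$ and $x'$ vary. Fix a finite affine cover $(U_a)$ of $S$. For $C\subset S$ and $x,x'\in U_a$, a class in $H^1_{\dR}(C,\{x,x'\})$ is given by a \v Cech--de Rham 1-cocycle $\rho=(\rho_a,\rho_{ab})$ and two values $e,e'$ at $x,x'$ in the chart $U_a$. We write its pairing with $\gamma_{x,x'}$ as
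\begin{equation}\label{pair}
\int_x^{x'}\rho_a-(e'-e).
\end{equation}
Horizontality says that the first term is a locally analytic function of $x'$ with differential $\rho_a$.

Now represent a class in $F^1H^2_{\dR}(S)$ by a cocycle $\omega=(\omega_a,\eta_{ab})$ of 2-forms and 1-forms. Suppose that for every smooth curve $C\subset S$ we are given a \emph{trivialization} $\theta_C$. By this we mean 1-forms $\theta_{C,a}$ on $C\cap U_a$ with
\[
\theta_{C,b}-\theta_{C,a}=\eta_{ab}|_C .
\]
These data define a class $c_Z\in F^1H^2_{\dR}(S,Z)$ for every configuration $Z$.

Fix a very ample $\calo(1)$ and put $q=h^0(\Omega^1_S)$. Take $m$ so large that $h^0(\calo(m))>q+1$ and
\[
H^0(\Omega_S^1(-m))=H^1(\Omega_S^1(-m))=H^0(\Omega_S^2(-m))=0 .
\]
Let $C=\{s_0=0\}$ be a smooth member of $|\calo(m)|$ with a rational point, and let $C_t=\{s_0=ts_1\}$ be a pencil. Choose distinct points $x,x'\in C(\Q_p)$ outside the base locus, and a point $o\in S(\Q_p)$ outside $C$. By Bertini's theorem there are smooth curves $\Gamma\ni o,x$ and $\Gamma'\ni o,x'$ transverse to $C$ at $x$ and $x'$ respectively.

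Over an \'etale neighbourhood of $t=0$, the points $x,x'$ extend to sections $x(t)\in C_t\cap\Gamma$ and $x'(t)\in C_t\cap\Gamma'$. Gluing $C_t,\Gamma,\Gamma'$ at $x(t),x'(t),o$ gives a \emph{triangle} $Z_t$. The triangle $Z_0$ carries the loop
\[
\gamma=\gamma_{o,x}+\gamma_{x,x'}+\gamma_{x',o}\in D(H_1(\ol Z_0)).
\]
The cone of the folding map $Z_0\sqcup Z_0\to Z_0$ gives a natural map $H_1(\ol Z_0)\to E(Z_0\sqcup Z_0)$. Let $\delta(0)$ be the image of $\gamma$; its boundary is $(\gamma,-\gamma)$. Let $\delta(t)\in D(E(Z_t\sqcup Z_0))$ be its parallel transport. For small $t\in\Q_p$ put
\[
\Per(t)=\langle c_{Z_t\sqcup Z_0},\delta(t)\rangle .
\]

\begin{Lem}\label{key}
Suppose that $\Per(t)$ vanishes near $t=0$ for all such choices. Then the class of $\omega$ is zero. If $\omega$ is the zero cocycle, then for every $C$ as above $\theta_C$ is the restriction of a global $1$-form on $S$.
\end{Lem}

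No continuity of $C\mapsto\theta_C$ is assumed.

\begin{proof}
Signs written $\pm$ depend only on conventions and play no role.

\emph{Step 1: $\theta_{C_t}$ is analytic in $t$.} Let $\mathcal C$ be the total space of the pencil over a small affine neighbourhood of 0. The class of $\eta$ in $H^1(C_t,\Omega^1)$ vanishes for all rational $t$, so there is an algebraic family of trivializations $\theta^0_t$. Let $\psi_1(t),\dots,\psi_g(t)$ be an algebraic basis of the holomorphic forms on $C_t$, and write
\[
\theta_{C_t}=\theta^0_t+\sum_i\beta_i(t)\psi_i(t).
\]
Fix $x_0\in C(\Q_p)$ outside the base locus. The functions $\int_{x_0}^x\psi_i(0)$ have linearly independent differentials. So there are $x_1,\dots,x_g$ outside the base locus for which the matrix $\big(\int_{x_0}^{x_j}\psi_i(0)\big)$ is invertible. For the triangle with corners $x_0,x_j,o$, the equation $\Per(t)=0$ reads
\[
\sum_i\beta_i(t)\int_{x_0(t)}^{x_j(t)}\psi_i(t)=\text{an analytic function of }t .
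\]
The coefficients are analytic, so the $\beta_i$ are analytic near 0.

\emph{Step 2: the derivative of the period.} Replace each $\beta_i$ by its Taylor polynomial of degree one. This gives an algebraic family of trivializations whose period is $O(t^2)$. Lift it to absolute 1-forms $\tilde\theta_a$ on $\mathcal C$. Along $C$ we have
\[
\omega_a-d\tilde\theta_a=dt\wedge\rho_a,\qquad
\eta_{ab}-\tilde\theta_b+\tilde\theta_a=\rho_{ab}\,dt,
\]
where $\rho_a$ is a regular 1-form on $C\cap U_a$ and $\rho_{ab}$ is a regular function. For $x\in U_a$, let $\tau\in T_x\Gamma$ be the vector with $dt(\tau)=1$, and put
\[
e(x,\Gamma)=(\theta_{\Gamma,a}-\tilde\theta_a)(\tau).
\]

The Gauss--Manin derivative of the family of relative classes is computed by lifting the cocycle to absolute forms and applying the total differential. Use $\tilde\theta$ on $\mathcal C$, and pull-backs on all the constant pieces. The differential vanishes except on $\mathcal C$, where it is $dt\wedge\rho$, and at the two moving nodes, where it is $e\,dt$. Hence, up to signs, the derivative at 0 is the image of
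\[
(\rho;\,e(x,\Gamma),\,e(x',\Gamma'))\in H^1_{\dR}(C,\{x,x'\})
\]
in $H^2_{\dR}(S,Z_0\sqcup Z_0)$. Pairing it with $\delta(0)$ amounts to pairing this class with $\gamma_{x,x'}$. As $\delta(t)$ is horizontal, the result is the derivative of the period, which is zero. By \eqref{pair},
\[
e(x',\Gamma')-e(x,\Gamma)=\pm\int_x^{x'}\rho_a\qquad(x,x'\in U_a).
\]
Keep $o$ fixed. Then $e(x,\Gamma)=e(x)$ is independent of $\Gamma$ and locally analytic, and
\begin{equation}\label{de}
de=\pm\rho_a .
\end{equation}

Put $\Theta_a(x)=\tilde\theta_a(x)+e(x)\,dt\in T^*_xS$. This covector restricts to $\theta_{C,a}$ on $T_xC$ and to $\theta_{\Gamma,a}$ on $T_x\Gamma$. So it depends neither on the pencil nor on $\tilde\theta$, and $\Theta_b-\Theta_a=\eta_{ab}$.

\emph{Step 3: $\Theta_a$ is algebraic.} Let $y$ be a geometric point of $C\cap U_a$. Choose two pencils, given by sections $s_1,s_1'$ which do not vanish at $y$, such that $f=s_1/s_1'$ is \'etale on $C$ at $y$. Along $C$ we have $dt'=f\,dt$. Comparing the two expressions for $\Theta_a$ gives
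\[
e=r+fe',
\]
with $r$ a rational function on $C$ which is regular at $y$. Differentiating and using \eqref{de} for both pencils, we get
\[
e'\,df=\pm\rho_a\mp f\rho'_a-dr .
\]
So outside finitely many points $e'$ agrees with a rational function which is regular at $y$. As $C(\Q_p)$ is infinite and $y$ is arbitrary, $\Theta_a$ is given by a regular section of $\Omega^1_S|_C$ over $C\cap U_a$.

Thus $\eta$ dies in $H^1(C,\Omega^1_S|_C)$. By the choice of $m$ it is zero in $H^1(S,\Omega^1_S)$. Changing all the data by a coboundary, we may assume $\eta=0$. Then $\omega$ is a global 2-form, and the $\Theta_a$ glue to an element of
\[
H^0(C,\Omega^1_S|_C)=H^0(S,\Omega^1_S)
\]
which restricts to $\theta_C$. This proves the last assertion of the lemma.

\emph{Step 4: $\omega=0$.} Apply Step 3 to each $C_t$ with $t$ small. It gives a global form $\Theta(t)$ restricting to $\theta_{C_t}$. Restriction to $C_t$ is injective, so by Step 1
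\[
\Theta(t)=\Theta(0)+t\dot\Theta+O(t^2).
\]
We may therefore take $\tilde\theta=\Theta(0)+t\dot\Theta$. Then $e=0$, so $\rho=0$ by \eqref{de}. Global 1-forms are closed, so $\omega=dt\wedge\dot\Theta$ along $C$. In other words
\[
\dot\Theta|_C=\pm s_1\Res_C(\omega/s_0).
\]
This holds for every pencil. If $\omega\neq0$, it does not vanish identically along $C$, and as $s_1$ varies the right-hand sides span a space of dimension $h^0(\calo(m))-1>q$. The left-hand sides lie in a space of dimension $q$. Hence $\omega=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
(a) We may assume $\dim X\geq2$. Let $P=\bigoplus\Pic C$, where $C$ runs over the normalizations of the integral curves in $X$. Let $R$ be the kernel of the surjection $P\to\CH_0(X)$. Let $\hat P$ be the direct sum of the $p$-adic completions of the groups $\Pic C$. Lift $a$ to $\tilde a\in P$.

Suppose that $\tilde a$ lies in the $\Q_p$-span of $R$ in $\hat P\otimes\Q$. Then $p^j\tilde a\in\Z_pR$ for some $j$. Since $P/p^n=\hat P/p^n$, we get $p^j\tilde a\in R+p^{j+N}P$ for all $N$, which proves (a).

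Otherwise there is a homomorphism $\phi\colon\CH_0(X)\to\Q_p$, continuous on each $\Pic^0C$, with $\phi(a)\neq0$. Choose a finite extension $L/K$ over which $a$ is a sum of rational points. These are $\Q_p$-points of the Weil restriction $Y=\Res_{L/\Q_p}X_L$. Take a smooth complete intersection surface $S\subseteq Y$ through them. They define a cycle $a'$ on $S$ with torsion Albanese image. The composite
\[
\phi'\colon\CH_0(S)\to\CH_0(S_L)\to\CH_0(X)\xrightarrow{\ \phi\ }\Q_p
\]
is continuous on the Picard group of each curve, and $\phi'(a')=[L:K]\phi(a)\neq0$.

On a smooth curve $C\subset S$, the restriction of $\phi'$ to $\Pic^0C$ is the abelian integral of a unique holomorphic form $\theta_C$. These forms trivialize the zero cocycle. Their integral around any triangle is $\phi'(0)=0$, so Lemma \ref{key} applies. Take $C$ of large degree through the support of $a'$. Then $\theta_C$ comes from the Albanese variety of $S$, so $\phi'(a')=0$. This is a contradiction.

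(b) We identify $H^2(\ol S,\Q_p(2))$ with $H_2(\ol S)$. We first show that a class in $H^1_e$ dies in
\[
\mathfrak E=\varinjlim_ZH^1\big(K,H_2(\ol S,\ol Z)\big),
\]
where $Z$ runs over the reduced, possibly singular, curves in $S$.

Choose $L/K$ with $S(L)\neq\emptyset$. Take a smooth complete intersection surface $S'\subseteq\Res_{L/\Q_p}S_L$ through a rational point. By weak Lefschetz, $H_2(\ol{S'})$ maps onto the representation induced from $L$ by $H_2(\ol S)$. Shapiro's lemma and corestriction give a map
\[
H^1_e(\Q_p,H_2(\ol{S'}))\to H^1_e(K,H_2(\ol S)).
\]
It is onto, because the map on $D_{\dR}/F^0$ is onto. It is compatible with passing to relative homology. So for this first claim we may assume that $K=\Q_p$ and $S(K)\neq\emptyset$.

Let $\lambda$ be a linear form on $\mathfrak E$. For a configuration $Z$, composing $\lambda$ with the exponential of $E(Z)$ gives an element of
\[
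\big(D_{\dR}(E(Z))/F^0\big)^*=F^1H^2_{\dR}(S,Z).
\]
These elements are compatible with maps of configurations, and each kills $D(E(Z))$. Represent the one for $Z=\emptyset$ by a cocycle $\omega$. The others are then given by trivializations, unique up to one common global 1-form. We remove this ambiguity by fixing the trivialization on one ample curve. The resulting $\theta_C$ satisfy the hypothesis of Lemma \ref{key}, since $\delta(t)\in D(E(Z_t\sqcup Z_0))$. So the class of $\omega$ is zero, which means that $\lambda$ kills $H^1_e$. As $\lambda$ is arbitrary, the claim follows.

Return to general $K$. The Hochschild--Serre spectral sequence of $S$ degenerates, so a class in $H^1_e$ lifts to some $\xi\in H^3(S,\Q_p(2))$. For $U=S\setminus Z$ we have $H_2(\ol S,\ol Z)=H^2(\ol U,\Q_p(2))$. By the claim, for large $Z$ the class $\xi|_U$ comes from some $\xi'\in H^2(K,H^1(\ol U,\Q_p(2)))$.

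The quotient $H^1(\ol U,\Q_p(2))/H^1(\ol S,\Q_p(2))$ is a direct summand of $\bigoplus\Q_p(1)$, the sum being over the components of $\ol Z$. The image of $\xi'$ in $H^2$ of this sum gives the residues of $\xi$, and these are zero. Moreover $H^2(-,\Q_p(1))$ of the constant field of a component injects into that of any dense open subset of the component, by restriction to a closed point. So this image is zero, and $\xi'$ comes from $H^2(K,H^1(\ol S,\Q_p(2)))$. Subtracting a preimage from $\xi$ gives the required lift.
\end{proof}

\begin{Cor}\label{lift}
Let $X$ be a variety over a completion $K$ of a number field, and let $\ell$ be any prime. Let $a\in A_0(X)\otimes\Q$ have trivial Abel--Jacobi class in $H^1(K,V_\ell A)$. Then $a$ is the image of some $u\in A_0(X)_{(\ell)}$ with $\cl(u)=0$ in $H^{2d}(X,\Z_\ell(d))$.
\end{Cor}

\begin{proof}
For each $N$, the element $a$ is the image of $\ell^Ny_N$ for some $y_N\in A_0(X)_{(\ell)}$. If $K$ is $\ell$-adic this is Proposition \ref{local}(a). Otherwise it holds because $\Pic^0C$ modulo torsion is $\ell$-divisible for every curve $C$. The $\Z_\ell$-module $H^{2d}(X,\Z_\ell(d))$ is finitely generated. So the rational class of $a$ is zero, and each $\cl(y_N)$ is torsion. Take $u=\ell^Ny_N$ with $N$ large.
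\end{proof}

\section{Proofs of the main theorems}

The argument has two parts. First we move the adelic zero-cycle to a surface without creating a new obstruction (Lemma \ref{slice}). On the surface, duality produces a global class in \'etale motivic cohomology. We use Section 2 to make it algebraic at every place, and (iii) then makes it algebraic over $k$ (Proposition \ref{surface}).

\begin{Lem}\label{curve}
Let $C\subset X$ be a smooth complete intersection curve.
\begin{enumerate}
\item[(a)] For every $v$, the group $\cl(\Pic^0C_v)$ is a $\Z_\ell$-submodule of $H^{2d}(X_v,\Z_\ell(d))$. It has finite index in the closure of $\cl(A_0(X_v))$.
\item[(b)] For almost all $v$, let $\mathcal X_v$ be the smooth model of $X_v$ obtained by spreading out. Then every class of integral degree coming from $H^{2d}(\mathcal X_v,\Z_\ell(d))$ is the class of a zero-cycle on $C_v$. This applies in particular to the class of any zero-cycle on $X_v$.
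\end{enumerate}
\end{Lem}

\begin{proof}
(a) The compact group $\Pic^0C_v$ maps onto its $\ell$-adic completion. Any element of $A_0(X_v)$ has a multiple with the same Albanese image as some element of $\Pic^0C_v$. By Corollary \ref{lift} their difference has torsion class.

(b) Let $v\nmid\ell$ be a place where $X$ and the complete intersection $C$ have good reduction, with residue field $\mathbb F$. Proper base change and duality identify $H^{2d}(\mathcal X_v,\Z_\ell(d))$ with the pro-$\ell$ part of $\pi_1^{\mathrm{ab}}(X_{\mathbb F})$. By Lefschetz this is a quotient of $\pi_1^{\mathrm{ab}}(C_{\mathbb F})$, which is the profinite completion of $\Pic C_{\mathbb F}$. Finally, $\Pic^0C_{\mathbb F}$ is finite and divisors on $C_{\mathbb F}$ lift to $C_v$.
\end{proof}

The use of Hilbert's theorem to control a Brauer group in the next lemma follows Harari \cite{Ha}.

\begin{Lem}\label{slice}
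Let $d\geq2$, and let $(z_v)$ be a family of constant degree orthogonal to $\Br X\{\ell\}$. There are a surface $S$, a morphism $f\colon S\to X$ inducing an isomorphism of Albanese varieties, and a family $(z'_v)$ on $S$ orthogonal to $\Br S\{\ell\}$, with $\cl(f_*z'_v)=\cl(z_v)$ for all $v$.

If $H^2(X,\calo_X)=0$, we can arrange that $H^2(\ol S,\Q_\ell(1))=V_0\oplus W$, where Galois acts on $V_0$ through a finite group, and where either $W=0$, or $\dim W\geq3$ and the Galois image in $\mathrm O(W)$ is open and contains a reflection.
\end{Lem}

\begin{proof}
For $d=2$ take $S=X$. For $d\geq3$ it suffices to lower the dimension by one.

Take $C$ as in Lemma \ref{curve}. For almost all $v$ we may replace $z_v$ by a cycle on $C_v$ with the same class. At each remaining place, move the points of $z_v$ slightly, over their residue fields, so that they become algebraic over $k$ and avoid $C$. The class of a point modulo $\ell^N$ is locally constant. So by Lemma \ref{curve}(a) the change in $\cl(z_v)$ can be compensated by a cycle on $C_v$. Now all $z_v$ are supported on a smooth closed subscheme $Z\subset X$, the disjoint union of $C$ and finitely many closed points.

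Let $X'$ be the blow-up of $X$ along $Z$, with exceptional divisor $E$. It has the same Brauer group and Albanese variety as $X$. For $H$ ample on $X$ and $m$ large, $mH-E$ is very ample. Let $Y$ be a smooth member. It has the same Albanese variety, and it meets each fibre of $E\to Z$ in a non-empty linear space. So all the $z_v$ lift to $Y$. Evaluation of $\Br X\{\ell\}$ factors through $\cl$. It is therefore enough to choose $Y$ so that
\begin{equation}\label{restr}
H^2(X',\Q_\ell/\Z_\ell(1))\to H^2(Y,\Q_\ell/\Z_\ell(1))
\end{equation}
is onto. For $d\geq4$ this is weak Lefschetz.

Let $d=3$. The arithmetic monodromy group of the family of smooth members, acting on $H^2(\ol Y,\Q_\ell/\Z_\ell(1))$, is a compact $\ell$-adic Lie group. By Hilbert's theorem in the form of \cite[\S10.6]{Se}, there is a member $Y$ over $k$ whose Galois image is this whole group.

A Galois-invariant class $x$ is then fixed by the Picard--Lefschetz transformations. So $\langle x,\nu\rangle\nu=0$ for every vanishing cycle $\nu$. As $\nu^2=-2$, the class $\nu$ is primitive modulo torsion, and hence $\langle x,\nu\rangle=0$. The vanishing cycles generate the kernel of the surjection $H_2(\ol Y,\Z_\ell)\to H_2(\ol{X'},\Z_\ell)$. So restriction is an isomorphism on the Galois invariants of geometric $H^2(-,\Q_\ell/\Z_\ell(1))$. It is also an isomorphism on geometric $H^0$ and $H^1$. The Hochschild--Serre spectral sequence and the five lemma show that \eqref{restr} is onto.

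Finally suppose that $H^2(X,\calo_X)=0$. This condition passes to the blow-ups and to the sections of dimension at least 3. In the last step, $H^2(\ol Y,\Q_\ell(1))$ is the sum of $H^2(\ol{X'},\Q_\ell(1))$, which is spanned by divisors, and the vanishing cohomology $W$. By \cite[4.4.1]{De}, the geometric monodromy on $W$ is finite or open in $\mathrm O(W)$. It is finite exactly when the vanishing lattice is negative definite. In that case $W$ is spanned by divisors and can be put into $V_0$. Otherwise $W$ has positive index at least 2 and contains a vanishing cycle, so $\dim W\geq3$.
\end{proof}

We recall two results on surfaces. Cohomology with $\ell$-adic coefficients is continuous \'etale cohomology.

First, for a surface $S$ over a field of characteristic 0, put $L(S)=H^4_{\text{\'et}}(S,\Z(2))_{(\ell)}$. By \cite{Ka} there is a functorial exact sequence
\begin{equation}\label{kahn}
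0\to\CH_0(S)_{(\ell)}\to L(S)\xrightarrow{\ \alpha\ }H^3_{\nr}(S,\Q_\ell/\Z_\ell(2))\to0,
\end{equation}
and the cycle class extends to $L(S)$. The derived $\ell$-completion of $R\Gamma_{\text{\'et}}(S,\Z(2))$ is $R\Gamma(S,\Z_\ell(2))$. The square formed by completion and rationalization is homotopy cartesian. This gives an exact sequence
\begin{multline}\label{MV}
H^3(S,\Q_\ell(2))\xrightarrow{\ \partial\ }L(S)\to(\CH_0(S)\otimes\Q)\oplus H^4(S,\Z_\ell(2))\\
\to H^4(S,\Q_\ell(2)).
\end{multline}
Up to sign, $\alpha\partial$ is restriction to the function field followed by reduction to $\Q_\ell/\Z_\ell(2)$.

Second, let $S$ be a surface over a $p$-adic field with good reduction $S_{\mathbb F}$, and let $\ell\neq p$. By Saito and Sato \cite[Theorem 2.13]{SS}, the third Kato homology group of the smooth model vanishes. This says that the residue map is injective:
\begin{equation}\label{SS}
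H^3_{\nr}(S,\Q_\ell/\Z_\ell(2))\hookrightarrow\Br(S_{\mathbb F})\{\ell\}.
\end{equation}

Now let $S$ be a surface over $k$, with $V$ as in Section 1, and fix a smooth projective model over a ring of $\Sigma_0$-integers. Let $\mathcal T$ be the set of places $v\notin\Sigma_0$, $v\nmid\ell$, for which $\Br(S_{\mathbb F_v})\{\ell\}$ is finite. To treat both theorems at once we use a condition weaker than (ii):
\begin{enumerate}
\item[(ii$'$)] a class in $H^1_g(k,V)$ which is trivial at almost all $v\in\mathcal T$ is zero.
\end{enumerate}

\begin{Prop}\label{surface}
Let $S$ satisfy {\rm(i)}, {\rm(ii$'$)} and {\rm(iii)}. Let $(z_v)$ be a family of constant degree $n$ orthogonal to $\Br S\{\ell\}$, and let $T$ be a finite set of places. Then some $\hat z\in\CH_0(S)\otimes\Z_\ell$ of degree $n$ satisfies $\cl(\hat z)_v=\cl(z_v)$ for all $v\in T$.
\end{Prop}

\begin{proof}
Fix a smooth hyperplane section $C\subset S$. Let $\Sigma$ be a finite set of places containing $T$, $\Sigma_0$, the archimedean places, those above $\ell$, and the exceptions in Lemma \ref{curve}(b). Let $\mathcal S$ be the model over the $\Sigma$-integers, and let $G_\Sigma$ be the Galois group with ramification restricted to $\Sigma$. Zero-cycles extend to $\mathcal S$ by taking closures. With $\Q_\ell$-coefficients the Hochschild--Serre spectral sequences of $\mathcal S$ and of each $S_v$ degenerate, and only Galois cohomology in degrees at most 2 occurs.

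The space $H^1(G_\Sigma,V)$ is finite-dimensional. So for any such $\Sigma$, condition (ii$'$) provides a finite set $Q\subseteq\mathcal T\setminus\Sigma$ with this property:
\begin{equation}\label{Q}
\text{a class in $H^1(G_{\Sigma\cup Q},V)$, de Rham above $\ell$ and trivial at $Q$, is zero.}
\end{equation}
Under (ii) we can take $Q=\emptyset$.

\emph{Step 1: a global cohomology class.} Poitou--Tate duality \cite{Sa,GS} gives an exact sequence
\[
H^4(\mathcal S,\Z_\ell(2))\to\bigoplus_{v\in\Sigma}\hat H^4(S_v,\Z_\ell(2))\to
\operatorname{Hom}\big(H^2(\mathcal S,\Q_\ell/\Z_\ell(1)),\Q/\Z\big),
\]
where the hat denotes Tate's modification at the archimedean places. On cycle classes the second map is the Brauer--Manin pairing, to which the places outside $\Sigma$ do not contribute. So there is $\gamma_0\in H^4(\mathcal S,\Z_\ell(2))$ with $\gamma_{0,v}=\cl(z_v)$ for all $v\in\Sigma$. This also holds in the unmodified groups at archimedean places: the difference is a norm from $H^4(\ol S,\Z_\ell(2))=\Z_\ell$ and has degree 0.

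Choose a zero-cycle $h_0$ of degree $n$ with rational coefficients. The image of $\gamma_0-\cl(h_0)$ in $H^1(G_\Sigma,V_\ell A)$ is everywhere locally in the image of the Kummer map. By (i) it lies in $A(k)\otimes\Q_\ell$. So it is the Abel--Jacobi class of $w_1+w_2$, for some $w_1\in\Div^0C\otimes\Q$ and $w_2\in\Div^0C\otimes\Z_\ell$. Put
\[
h=h_0+w_1,\qquad\gamma=\gamma_0-\cl(w_2).
\]
With $\Q_\ell$-coefficients, $\gamma-\cl(h)$ lies in $H^2(G_\Sigma,V(1))$.

For every place $v$ there is a zero-cycle $y_v$ with $\cl(y_v)=\gamma_v$. This follows from Lemma \ref{curve}(a) for $v\in\Sigma$, and from Lemma \ref{curve}(b) for $v\notin\Sigma$. The difference $y_v-h$ has degree 0 and trivial Abel--Jacobi class. By Corollary \ref{lift} we can change $y_v$ within $\CH_0(S_v)_{(\ell)}$ so that
\begin{equation}\label{yv}
\cl(y_v)=\gamma_v\qquad\text{and}\qquad y_v=h\ \text{ in }\CH_0(S_v)\otimes\Q .
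\end{equation}

\emph{Step 2: a global motivic class.} By \eqref{yv}, $\gamma-\cl(h)$ is locally trivial everywhere. The representation $V$ is self-dual. So the kernel of
\[
H^2(G_{\Sigma\cup Q},V(1))\to\bigoplus_{v\in\Sigma\cup Q}H^2(k_v,V(1))
\]
is dual to the corresponding kernel on $H^1(G_{\Sigma\cup Q},V)$, which vanishes by \eqref{Q}. Hence $\gamma=\cl(h)$ in $H^4(S,\Q_\ell(2))$. By \eqref{MV} there is $\zeta\in L(S)$ with image $(h,\gamma)$. By \eqref{yv} and \eqref{MV} over $k_v$, we have for every $v$
\[
\zeta_v=y_v+\partial\xi_v\qquad\text{with }\xi_v\in H^3(S_v,\Q_\ell(2)).
\]

\emph{Step 3: making $\zeta$ locally algebraic.} The class $\alpha(\zeta)$ has a nonzero residue along only finitely many fibres of $\mathcal S$. Enlarge $\Sigma$ to contain those places, and choose $Q$ again as in \eqref{Q}. Let $N_v\subseteq H^3(S_v,\Q_\ell(2))$ be the subspace of classes vanishing on a dense open subset. It is killed by $\alpha\partial$.

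We claim that there is a class $\xi$ in $H^3(-,\Q_\ell(2))$ of the model over the $(\Sigma\cup Q)$-integers with
\[
\xi|_{S_v}-\xi_v\in N_v\qquad\text{for all }v\in\Sigma .
\]
At archimedean $v$ there is no condition, because all of $H^3(S_v,\Q_\ell(2))$ is supported on $C_v$. At finite $v$ we have $H^0(k_v,V_\ell A)=0$, so there is an exact sequence
\[
0\to H^2\big(k_v,H^1(\ol S,\Q_\ell(2))\big)\to H^3(S_v,\Q_\ell(2))\to H^1(k_v,V(1))\to0 .
\]
There is a similar global sequence. Put $L_v=H^1_e(k_v,V(1))$ for $v\mid\ell$, and $L_v=0$ otherwise. By Proposition \ref{local}(b), the image of $N_v$ contains $L_v$. The map
\[
H^1(G_{\Sigma\cup Q},V(1))\to\bigoplus_{v\in\Sigma}H^1(k_v,V(1))/L_v
\]
is onto, because by Poitou--Tate the dual of its cokernel is a quotient of the space of classes in \eqref{Q}. The map
\[
H^2\big(G_{\Sigma\cup Q},H^1(\ol S,\Q_\ell(2))\big)\to\bigoplus_{v\in\Sigma}H^2\big(k_v,H^1(\ol S,\Q_\ell(2))\big)
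\]
is onto as well, because $H^0(k,V_\ell A(-1))=0$ for weight reasons. The claim follows.

Put $\zeta'=\zeta-\partial\xi$. We check that $\alpha(\zeta')$ vanishes at every place.
\begin{itemize}
\item For $v\in\Sigma$ it vanishes by the choice of $\xi$.
\item For $v\in Q$ it lies in the image of the vector space $H^3(S_v,\Q_\ell(2))$. This image is zero, because the target is finite by \eqref{SS}.
\item For all other $v$ its residue is zero, so it vanishes by \eqref{SS}.
\end{itemize}
By (iii), $\alpha(\zeta')=0$. By \eqref{kahn}, $\zeta'$ lies in $\CH_0(S)_{(\ell)}$, and its class is $\gamma$. So $\hat z=\zeta'+w_2$ has class $\gamma_0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $S$ from Lemma \ref{slice}. Proposition \ref{surface} gives an element of degree 1 in $\CH_0(S)\otimes\Z_\ell$. Hence $\ell\nmid I(S)$, and $I(X)$ divides $I(S)$. The last assertion follows by varying $\ell$, the case of curves being Saito's theorem.
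\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
By the theorem of Artin and Grothendieck (see \cite{Ta}), the hypothesis makes $\Br\{\ell\}$ finite for all surfaces over finite fields of characteristic $\neq\ell$. So $\mathcal T$ contains almost all places. We check (ii$'$) for each summand of $V=V_0\oplus W$ in Lemma \ref{slice}. Let $s$ be a class which is trivial at almost all places.

For $V_0$, the restriction of $s$ to a splitting field is a homomorphism killing almost all Frobenius elements. So $s=0$.

For $W\neq0$, a cocycle representing $s$ gives a Galois image $G\subset W\rtimes\mathrm O(W)$. Suppose that $G\cap W\neq0$. Since $W$ is irreducible, $G$ is then open, and it meets both components. Every $g\in\mathrm O(W)$ with $\det(-g)=-1$ has the eigenvalue 1. The pairs $(w,g)$ with
\[
\det(-g)=-1,\qquad(g-1)W+\Q_\ell w=W
\]
form a dense Zariski open subset of one component. By Chebotarev's theorem it contains the Frobenius elements of infinitely many places. At these places $s$ is nontrivial, which is a contradiction.

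So $G\cap W=0$, and the Lie algebra of $G$ is isomorphic to the semisimple algebra $\mathfrak{so}(W)$. By Whitehead's lemma an open subgroup of $G$ fixes a point of $W$, and so $s=0$. We conclude as for Theorem \ref{main}.
\end{proof}

\begin{Cor}
A surface with $p_g=0$ satisfies \eqref{conj} as soon as its Albanese variety has finite Tate--Shafarevich group and its group $\Sha^3_{\nr}$ vanishes.
\end{Cor}

\begin{proof}
Take $S=X$. Galois acts on $V$ through a finite group. Over a splitting field, a class in $H^1_g$ becomes an everywhere unramified homomorphism to $V$. It vanishes because the class number is finite, so (ii) holds.
\end{proof}

\section{A description of the Brauer set}

Lemma \ref{slice} and Proposition \ref{surface} keep track of the local cycle classes. They therefore also give the cohomological form of weak approximation for zero-cycles predicted in \cite{CT99}.

\begin{Thm}
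Let $X$ be a variety of dimension $d\geq2$ over $k$ satisfying {\rm(i)}. Assume {\rm(ii)} and {\rm(iii)} for all surfaces over $k$. Then a family $(z_v)$ of local zero-cycles of constant degree is orthogonal to $\Br X\{\ell\}$ if and only if its class lies in the closure of the image of
\[
\CH_0(X)\to\prod_vH^{2d}(X_v,\Z_\ell(d)).
\]
If $H^2(X,\calo_X)=0$, then {\rm(ii)} can be replaced as in Theorem \ref{second}.
\end{Thm}

\begin{proof}
A class in $\Br X\{\ell\}$ evaluates to zero at almost all places. At the other places its evaluation factors through the cycle class modulo a power of $\ell$. With reciprocity, this proves that the condition is sufficient.

Conversely, let $(z_v)$ be orthogonal to $\Br X\{\ell\}$, and fix a finite set $T$ and an integer $N$. Lemma \ref{slice} and Proposition \ref{surface} give $\hat z\in\CH_0(X)\otimes\Z_\ell$ with the same classes as $(z_v)$ at $T$. Any $z\in\CH_0(X)$ congruent to $\hat z$ modulo $\ell^N$ has these classes modulo $\ell^N$.
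\end{proof}

\begin{Rem}
Condition (iii) is applied only to the class $\alpha(\zeta')$, which is constructed without it. The degree induces a homomorphism
\[
H^3_{\nr}(S,\Q_\ell/\Z_\ell(2))=L(S)/\CH_0(S)_{(\ell)}\to(\Z/I(S))\{\ell\}
\]
which sends $\alpha(\zeta')$ to 1 when the local cycles have degree 1. So for Theorem \ref{main} it is enough that $\Sha^3_{\nr}(S)\{\ell\}$ be divisible. Granting (i) and (ii), any counterexample to \eqref{conj}, in any dimension, yields a surface whose $\Sha^3_{\nr}$ has a nontrivial finite quotient.
\end{Rem}

\end{document}
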